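\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Du}{\mathcal{D}\langle u\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
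\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[$C^*$-algebras with given non-stable $K$-theory]
{A construction of $C^*$-algebras with given non-stable $K$-theory,
and the $K_1$-injectivity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$C^*$-algebra; non-stable $K$-theory; $K_1$-injectivity;
properly infinite; separated graph; free product; group action.}
\subjclass[2020]{Primary 46L80; Secondary 46L05, 46L09, 46L55}

\begin{abstract}
We prove that every conical commutative monoid is the
Murray--von Neumann monoid of a $C^*$-algebra,
and that there is a properly infinite unital $C^*$-algebra
which is not $K_1$-injective.
The first result comes with a proof of a conjecture of Ara and Goodearl,
and the second answers a question of Blanchard, Rohde and R\o rdam.
Both follow from a computation of the projections,
and of the components of the unitary groups,
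of a universal $C^*$-algebra defined by two integer matrices.
We also show that every countable group is the group of components
of the unitary group of a separable $C^*$-algebra.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper deals with the two invariants of a unital $C^*$-algebra $\cA$
from which its $K$-groups are made.
One is the monoid $V(\cA)$ of Murray--von Neumann equivalence classes
of projections in matrices over $\cA$,
which is also defined when there is no unit.
The other is the group $U(\cA)/U_0(\cA)$
of path components of the unitary group.

The monoid $V(\cA)$ is commutative and {\em conical}:
$x+y=0$ forces $x=y=0$.
Examples of Villadsen \cite{V} and R\o rdam \cite{R} show that
it can be badly behaved even for simple $\cA$,
and one may ask whether it obeys any further law.

\medskip
\noindent
{\bfseries Realization Problem.}
Is every conical commutative monoid isomorphic to $V(\cA)$
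for some $C^*$-algebra $\cA$?
\medskip

For algebras over a field, the answer is affirmative
by the work of Bergman and Dicks \cite{Be,BD}.
Ara and Goodearl attached to a finitely separated graph $(E,C)$
a monoid $M(E,C)$ and a $C^*$-algebra $C^*(E,C)$.
They showed that every conical commutative monoid is of the form $M(E,C)$,
computed the $K$-groups of $C^*(E,C)$,
and conjectured that $M(E,C)\to V(C^*(E,C))$ is an isomorphism
(see \cite{AG1} and \cite[Section~7]{AG2}).
For ordinary graphs this had been proved in \cite{AMP}.
The algebraic arguments rest on leading terms,
and so they do not pass to completions.

A unital $C^*$-algebra $\cA$ is {\em $K_1$-injective}
if $U(\cA)/U_0(\cA)\to K_1(\cA)$ is injective.
It is {\em properly infinite}
if it contains two isometries with orthogonal ranges.

\medskip
\noindent
{\bfseries Injectivity Problem.}
Is every properly infinite unital $C^*$-algebra $K_1$-injective?
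\medskip

Purely infinite simple algebras are $K_1$-injective by Cuntz \cite{C},
and $\mathcal Z$-stable algebras by Jiang \cite{J}.
The classical counterexamples to $K_1$-injectivity,
such as $M_2(C(S^4))$, are finite.
Blanchard, Rohde and R\o rdam studied the problem in \cite{BRR}
and found several equivalent forms of it.
It is also discussed in the problem list \cite{STW}.
As far as we know, both problems have remained open.
Our two main theorems settle them.

\medskip
\noindent
{\bfseries Theorem} (Theorem~\ref{Thm:MainV}){\bfseries .}
Let a group $\Gamma$ act on a conical commutative monoid $M$.
Then $\Gamma$ acts on a $C^*$-algebra $\cA$
such that $V(\cA)\cong M$ equivariantly.

\medskip
\noindent
{\bfseries Theorem} (Theorem~\ref{Thm:MainU}){\bfseries .}
For the full unital free product $\cA=\cO_2*\cO_2$,
the group $U(\cA)/U_0(\cA)$ is free on two generators.
In particular, $\cA$ is properly infinite and not $K_1$-injective.
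\medskip

We also obtain the conjecture of Ara and Goodearl
(Corollary~\ref{Cor:AG}),
a formula for the monoid of any full free product
amalgamated over a finite dimensional algebra
(Corollary~\ref{Cor:free}),
and a realization of every countable group as $U(\cA)/U_0(\cA)$
(Theorem~\ref{Thm:groups}).

The treatment of group actions is taken from Katsura's paper \cite{Ka}
on actions on Kirchberg algebras.
His idea is to turn two integer matrices into generators and relations
of a $C^*$-algebra,
to let the symmetries of the matrices permute the generators,
and to compute the invariant, with its action, from the matrices.
A question on $C^*$-algebras is thereby changed into a search
for a suitable permutation presentation.
We make a similar reduction for non-stable $K$-theory,
and need two things for it.

The first is a family of $C^*$-algebras $\cU_{A,B}$.
They are the $C^*$-versions of Bergman's algebras,
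and they include those of \cite{AG2}.
The second, which is the new part of the paper,
is the computation of their invariants.
The matrices $A,B$ define a square complex $X_{A,B}$.
We prove that its components are the elements of $V(\cU_{A,B})$,
and that its fundamental groups are the groups $U/U_0$
of the corresponding corners
(Theorems~\ref{Thm:V} and \ref{Thm:U}).
The reason is roughly the following.
An invertible matrix over $\cU_{A,B}$ can be linearized,
and its invertibility is then witnessed by a scalar Hermitian matrix.
The witnesses form a convex set.
Their signatures determine vertices of $X_{A,B}$,
and an eigenvalue passing through zero moves the vertex along an edge.

Linearization is an old device,
used for instance by Atiyah and Bott \cite{AB}.
The separation argument which produces the witnesses
(Lemma~\ref{Lem:sep}) is of a kind known in robust control \cite{MT,P}
and in non-commutative real algebraic geometry \cite{HMP}.
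The complex $X_{A,B}$ is a commutative variant
of the Squier complex (see \cite{GS}).

Section~\ref{Sec:Pre} fixes the notation.
In Section~\ref{Sec:UAB} we define $\cU_{A,B}$
and state the two computations.
The main theorems are deduced from them in Section~\ref{Sec:Main},
and Section~\ref{Sec:Rel} applies them to known classes of algebras.
The last three sections contain the proofs of the computations.
Section~\ref{Sec:pencil} studies the convex set of witnesses,
Section~\ref{Sec:V} treats projections,
and Section~\ref{Sec:U} treats unitaries.
These proofs use only basic $C^*$-algebra theory and Bott periodicity.

\section{Preliminaries}\label{Sec:Pre}

\subsection{Permutation presentations of monoids}

All monoids are commutative, and $\N=\{0,1,\ldots\}$.
For a set $\Lambda$, let $F=\N^{(\Lambda)}$ be the free monoid
with basis $\{e_i\}_{i\in\Lambda}$, ordered coordinatewise.

\begin{definition}
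A {\em presentation} consists of sets $\Lambda,R$
and two $R\times\Lambda$ matrices $A,B$
whose rows $A_r,B_r$ ($r\in R$) are non-zero elements of $F$.
We write $M_{A,B}$ for the quotient of $F$
by the congruence generated by the pairs $(A_r,B_r)$.
We write $\Gamma_{A,B}$ for the group of pairs of permutations
of $R$ and $\Lambda$ which preserve both matrices.

If a group $\Gamma$ acts on a monoid $M$,
a {\em permutation presentation} of $M$ is a presentation
together with a homomorphism $\Gamma\to\Gamma_{A,B}$
and an equivariant isomorphism $M_{A,B}\cong M$.
\end{definition}

This is modelled on the notion for modules in \cite{Ka}.
We do not ask the relations to be independent,
and this makes existence easy.

\begin{lemma}\label{Lem:pres}
Every conical monoid $M$ with an action of a group
has a permutation presentation with $\Lambda=M\setminus\{0\}$
and $R=\Lambda\times\Lambda$, in which $e_x$ represents $x$.
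\end{lemma}

\begin{proof}
Put $A_{(x,y)}=e_{x+y}$ and $B_{(x,y)}=e_x+e_y$.
This makes sense because $M$ is conical.
The maps $e_x\mapsto x$ and $x\mapsto e_x$, $0\mapsto 0$
induce mutually inverse equivariant homomorphisms.
\end{proof}

\begin{definition}
The $2$-complex $X_{A,B}$ has vertex set $F$.
For $z\in F$ and $r\in R$ it has an oriented edge with label $r$
from $z+A_r$ to $z+B_r$.
For $z\in F$ and each pair of distinct $r,s\in R$ it has a square,
attached along the two paths from $z+A_r+A_s$ to $z+B_r+B_s$
with labels $r,s$ and $s,r$.
\end{definition}

The set of components of $X_{A,B}$ is $M_{A,B}$.
An edge path is determined by its initial vertex
and the labels and orientations of its edges.
Let $\Pi_{A,B}$ be the groupoid with object set $F$
whose morphisms are the homotopy classes of edge paths.
The group $\Gamma_{A,B}$ acts on it.

\begin{example}\label{Ex:O2}
Let $F=\N$, and take two relations, both equal to $(1,2)$.
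The component of $1$ has the vertices $n\geq1$,
and two edges $\alpha_n,\beta_n$ from $n$ to $n+1$.
There is a square $\alpha_n\beta_{n+1}=\beta_n\alpha_{n+1}$
for each $n\geq2$, but not for $n=1$.
Collapsing the tree formed by the $\alpha_n$, we find
\[
\pi_1(X_{A,B},1)=
\langle\,\beta_1,\beta_2,\ldots\mid\beta_{n+1}=\beta_n\ (n\geq2)\,\rangle .
\]
This is the free group on $\beta_1$ and $\beta_2$.
\end{example}

\subsection{Modules and positivity}

Let $\cD$ be a $C^*$-algebra.
By a {\em $\cD$-module} we always mean a right Hilbert module
isomorphic to $p\cD^n$ for a projection $p\in M_n(\cD)$.
Maps of such modules are matrices over $\cD$,
the algebra $\End(p\cD^n)=pM_n(\cD)p$ is a unital $C^*$-algebra,
and $V(\cD)$ is the monoid of isomorphism classes $[E]$ of modules.
If $W$ is a direct summand of $Y$, we identify $Y/W$ with $W^\perp$.
For $E=p\cD^n$ and a representation of $\cD$ on $H$, we put $E(H)=pH^n$.

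For a self-adjoint $q\in\End(Z)$,
the notation $q>0$ means that $q$ is positive and invertible.
We say that $q>0$ {\em on} a direct summand
if its compression to that summand has this property.
The condition is vacuous on the zero module.

\begin{lemma}\label{Lem:Finsler}
Let $q\in\End(Z)$ be self-adjoint and let $L\colon Z\to Y$ be a map.
The following are equivalent.
\begin{enumerate}
\item $q+tL^*L>0$ for some $t>0$.
\item $\omega(q)>0$ for all states $\omega$ of $\End(Z)$
with $\omega(L^*L)=0$.
\end{enumerate}
If $L$ has closed range, they hold exactly when $q>0$ on $\ker L$.
\end{lemma}

\begin{proof}
Clearly (1) implies (2).
If (1) fails, there are states $\omega_n$ with $\omega_n(q+nL^*L)\leq0$,
and any cluster point of them violates (2).
If $L$ has closed range, then $L^*L>0$ on $(\ker L)^\perp$.
So the states in (2) are those supported on the projection onto $\ker L$.
\end{proof}

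\subsection{$K_0$-groups and loops}\label{ssec:Bott}

We refer to \cite{Bl} for $K$-theory.
If $\cA$ has an approximate unit of projections,
then $K_0(\cA)$ is the Grothendieck group of $V(\cA)$.

Let $(\varphi_\lambda)_{\lambda\in\T}$ be a loop of isomorphisms
between two $\cA$-modules.
The based loop $\varphi_1^{-1}\varphi_\lambda$
defines an element $\beta(\varphi)\in K_0(\cA)$ by Bott periodicity.
This element is invariant under free homotopy,
additive under composition and direct sums,
zero for constant loops, and natural in $\cA$.
For a projection $p$, the loop $1+(\lambda-1)p$ gives $[p]$.

\section{The $C^*$-algebra $\cU_{A,B}$}\label{Sec:UAB}

We begin with a more general construction.
Let $\cD$ be a $C^*$-algebra with an approximate unit of projections.
For each $r$ in a set $R$,
let $a_r,b_r$ be non-zero projections in matrix algebras over $\cD$,
and let $S_r,T_r$ be the corresponding $\cD$-modules.

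\begin{definition}
We write $\Du$ for the universal $C^*$-algebra generated
by a homomorphic image of $\cD$
and the entries of rectangular matrices $u_r$ ($r\in R$) with
\[
u_r^*u_r=a_r,\qquad u_ru_r^*=b_r .
\]
\end{definition}

For a $\cD$-module $E=p\cD^n$ we put $\wh E=p\Du^n$.
Thus $u_r\colon\wh S_r\to\wh T_r$ is a unitary.
A map $E\to E'$ induces a map $\wh E\to\wh E'$,
denoted by the same letter.
We say that such a map is {\em defined over} $\cD$.
An approximate unit of $\cD$ is one for $\Du$.
Hence every $\Du$-module is isomorphic to a summand of some $\wh E$.

\begin{lemma}\label{Lem:rep}
Let $H_0$ be a representation of $\cD$.
For each $r$, let an isometry from a finite dimensional subspace
of $S_r(H_0)$ into $T_r(H_0)$ be given.
Then $\Du$ has a representation $H$, containing $H_0$
as a representation of $\cD$,
in which each $u_r$ extends the given isometry.
In particular, $\cD\to\Du$ is injective.
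\end{lemma}

\begin{proof}
Add a faithful representation to $H_0$, and call the sum $H_1$.
Let $H$ be the sum of $\kappa$ copies of $H_1$,
where $\kappa\geq\dim H_1$ is an infinite cardinal.
All the spaces $S_r(H)$ and $T_r(H)$ have dimension $\kappa$.
So the given isometries extend to unitaries $S_r(H)\to T_r(H)$.
\end{proof}

Our first computation is the $C^*$-analogue of a theorem of Bergman \cite{Be}.
It is proved in Section~\ref{Sec:V}.

\begin{theorem}\label{Thm:V}
The map $[E]\mapsto[\wh E]$ identifies $V(\Du)$
with the quotient of $V(\cD)$ by the congruence
generated by the pairs $([S_r],[T_r])$.
\end{theorem}

Now fix a presentation $(A,B)$.
Let $\cD=c_0(\Lambda)$, with minimal projections $p_i$.
A $\cD$-module is a finite dimensional Hilbert space graded by $\Lambda$.
So $V(\cD)=F$, and $c\in F$ is represented by
$E_c=\bigoplus_i(p_i\cD)^{c_i}$.

\begin{definition}
We put $\cU_{A,B}=\Du$
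for $\cD=c_0(\Lambda)$, $S_r=E_{A_r}$ and $T_r=E_{B_r}$.
For $c\in F$, we put $\cU_{A,B}(c)=\End(\wh E_c)$.
\end{definition}

The summands of $E_c$ are indexed by the pairs $(i,n)$ with $1\leq n\leq c_i$.
An element $\gamma\in\Gamma_{A,B}$ permutes the generators of $\cU_{A,B}$ by
\[
\gamma(p_i)=p_{\gamma i},\qquad
\gamma\big((u_r)_{(j,m),(i,n)}\big)=(u_{\gamma r})_{(\gamma j,m),(\gamma i,n)} .
\]
The relations are preserved, so $\Gamma_{A,B}$ acts on $\cU_{A,B}$.
In the same way $\gamma$ carries maps $\wh E_c\to\wh E_d$
to maps $\wh E_{\gamma c}\to\wh E_{\gamma d}$.
In particular, the stabilizer of $c$ acts on $\cU_{A,B}(c)$.
Theorem~\ref{Thm:V} gives the following.

\begin{corollary}\label{Cor:V}
The map $e_i\mapsto[p_i]$ induces a $\Gamma_{A,B}$-equivariant isomorphism
$M_{A,B}\cong V(\cU_{A,B})$.
\end{corollary}

Let $\cG_{A,B}$ be the groupoid with object set $F$
whose morphisms from $c$ to $d$ are the path components
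of the space of isomorphisms $\wh E_c\to\wh E_d$.
By polar decomposition, its group at $c$ is $U/U_0$ of $\cU_{A,B}(c)$.
The automorphism group of a graded finite dimensional space is connected.
Therefore any isomorphism $\varphi\colon\wh E\to\wh E'$
has a well-defined class $[\varphi]$ in $\cG_{A,B}$,
going from $[E]$ to $[E']$.
This class is an identity if $\varphi$ is defined over $\cD$.

Send the edge with label $r$ from $z+A_r$ to $z+B_r$
to the class of $1_{\wh E_z}\oplus u_r$.
Both sides of a square go to the class of $1_{\wh E_z}\oplus u_r\oplus u_s$.
So we get a $\Gamma_{A,B}$-equivariant functor
$\Theta\colon\Pi_{A,B}\to\cG_{A,B}$.
Our second computation is proved in Section~\ref{Sec:U}.

\begin{theorem}\label{Thm:U}
The functor $\Theta$ is an isomorphism of groupoids.
In particular, for every $c\in F$,
\[
U(\cU_{A,B}(c))/U_0(\cU_{A,B}(c))\cong\pi_1(X_{A,B},c).
\]
\end{theorem}

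\section{The proofs of the main theorems}\label{Sec:Main}

\begin{theorem}\label{Thm:MainV}
Let a group $\Gamma$ act on a conical monoid $M$.
Then there are a $C^*$-algebra $\cA$, an action of $\Gamma$ on $\cA$,
and an equivariant isomorphism $V(\cA)\cong M$.
If $x\neq0$ is an order unit of $M$ fixed by $\Gamma$,
we can take $\cA$ unital with $[1_\cA]$ corresponding to $x$.
If $M$ is countable, we can moreover take $\cA$ separable.
\end{theorem}

\begin{proof}
Take the permutation presentation of Lemma~\ref{Lem:pres}.
By Corollary~\ref{Cor:V}, the algebra $\cU_{A,B}$ has the required monoid
and action.
It is separable if $M$ is countable.
If $x$ is a fixed order unit, the corner $p_x\cU_{A,B}p_x$ is invariant.
Every projection over $\cU_{A,B}$ is subequivalent to a multiple of $p_x$,
so this corner has the same monoid.
\end{proof}

Taking $\Gamma=\Aut(M,x)$, we see that $\cA$ can be chosen so that
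the map $\Aut(\cA)\to\Aut(V(\cA),[1_\cA])$ is a split surjection.

\begin{theorem}\label{Thm:MainU}
Let $\cA=\cO_2*\cO_2$ be the full unital free product,
and let $s_1,s_2$ and $t_1,t_2$ be the canonical isometries of the two factors.
Then $U(\cA)/U_0(\cA)$ is freely generated by the classes of
\[
w=s_1t_1^*+s_2t_2^*\qquad\text{and}\qquad w'=s_1ws_1^*+s_2s_2^* .
\]
Hence the properly infinite algebra $\cA$ is not $K_1$-injective.
\end{theorem}

\begin{proof}
For the presentation in Example~\ref{Ex:O2},
the algebra $\cU_{A,B}=\cU_{A,B}(1)$ is the universal unital $C^*$-algebra
with two unitary $2\times1$ matrices $u_\alpha,u_\beta$.
Calling their entries $s_1^*,s_2^*$ and $t_1^*,t_2^*$,
we identify it with $\cA$.
The free generators of $\pi_1(X_{A,B},1)$ are the loops
$\beta_1\alpha_1^{-1}$ and $\alpha_1\beta_2\alpha_2^{-1}\alpha_1^{-1}$,
read from left to right.
Their images under $\Theta$ are the classes of
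$u_\alpha^*u_\beta=w$ and $u_\alpha^*(w\oplus1)u_\alpha=w'$.
Now Theorem~\ref{Thm:U} gives the first assertion.
A non-abelian group does not embed into $K_1(\cA)$.
\end{proof}

By \cite[Theorem~5.5]{BRR}, each statement below is equivalent
to a negative answer to the injectivity problem.

\begin{corollary}
\begin{enumerate}
\item The algebra $\cO_\infty*\cO_\infty$ is not $K_1$-injective.
\item There is a pull-back of two properly infinite unital $C^*$-algebras
along surjections which is not properly infinite.
\item There is a unital $C(X)$-algebra, with $X$ compact,
which is not properly infinite although all of its fibres are.
\end{enumerate}
\end{corollary}

\begin{example}
Let $F=\N$, and take $n$ relations equal to $(1,1)$.
Then $\cU_{A,B}$ is the full group algebra $C^*(\mathbb F_n)$
of the free group.
By Corollary~\ref{Cor:V},
every finitely generated projective module over it is free.
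The component of $k\geq1$ in $X_{A,B}$ has one vertex and $n$ loops.
It has no squares if $k=1$, and all commutator squares if $k\geq2$.
Hence $U/U_0$ is $\mathbb F_n$ for $C^*(\mathbb F_n)$,
and is $\Z^n$ for $M_k(C^*(\mathbb F_n))$ with $k\geq2$.
That the first group is non-abelian for $n\geq 2$ also follows from
the classical fact that $U(2)$ is not homotopy commutative
(see \cite{AJT}).
\end{example}

\begin{example}
Let $F=\N$, with the single relation $(m,n)$, where $2\leq m<n$.
Then $\cA=\cU_{A,B}$ is generated by the entries
of a universal unitary $n\times m$ matrix.
It has no projections other than $0$ and $1$.
For $k<l$, we have $\cA^k\cong\cA^l$
exactly when $k\geq m$ and $n-m$ divides $l-k$.
\end{example}

If $\cA$ is separable, the group $U(\cA)/U_0(\cA)$ is countable.
We close this section by showing that there is no other restriction.
The presentation used below treats generators as shared resources,
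an idea familiar from the theory of concurrent programs (compare \cite{Z}).

\begin{theorem}\label{Thm:groups}
Let a finite group $\Gamma$ act on a countable group $G$ by automorphisms.
Then $\Gamma$ acts on a separable unital $C^*$-algebra $\cA$
such that $U(\cA)/U_0(\cA)\cong G$ equivariantly.
\end{theorem}

\begin{proof}
Form the $2$-complex with one vertex $s_0$, an edge for each $g\in G$,
and a triangle with sides $g,h,gh$ for each pair $(g,h)$.
Its second barycentric subdivision $\Sigma$ is a countable simplicial complex
of dimension $2$ in which pairwise adjacent vertices span a simplex.
The group $\Gamma$ acts on it, and $\pi_1(\Sigma,s_0)\cong G$ equivariantly.
Exhaust the vertex set by finite invariant sets
$\{s_0\}=N_0\subset N_1\subset\cdots$.
Let $\Sigma_n$ be the full subcomplex on $N_n$,
and let $d(s)$ be the least $n$ with $s\in N_n$.

Let $F$ be free on the symbols $t$, $\ell_n$ ($n\in\N$),
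and $x_s,y_s$ for the vertices $s$.
Put $h_s=3y_s+\sum y_{s'}$,
where the sum is over the $s'\neq s$
which are not adjacent to $s$ and satisfy $d(s')\leq d(s)$.
For a list $s_1,\ldots,s_k$ of vertices, we have
\begin{equation}\label{Eq:res}
h_{s_1}+\cdots+h_{s_k}\leq3\sum_{s\in N_n}y_s
\end{equation}
exactly when the $s_i$ are distinct and span a simplex of $\Sigma_n$.
Indeed, a repetition or a non-adjacent pair
gives some $y_s$ a coefficient at least $4$,
while a simplex has at most three vertices.
We take the relations
\[
r_s=(t+h_s,\ 3t+x_s),\qquad
r_n=\Big(\ell_n,\ \ell_{n+1}+3\sum_{d(s)=n+1}y_s\Big).
\]
The group $\Gamma$ permutes the generators and the relations.
For a non-empty simplex $\sigma$ of $\Sigma_n$, put
\[
c(\sigma,n)=\ell_n+2|\sigma|\,t+\sum_{s\in\sigma}(x_s-h_s)
+3\sum_{s\in N_n}y_s\ \in F .
\]
These elements are distinct.
From \eqref{Eq:res} we read off the cells of $X_{A,B}$ at $c(\sigma,n)$.
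\begin{itemize}
\item The outgoing edges are $r_n$, which ends at $c(\sigma,n+1)$,
and the $r_s$ such that $s\notin\sigma$ and $\sigma\cup\{s\}\in\Sigma_n$,
which end at $c(\sigma\cup\{s\},n)$.
\item The incoming edges are $r_{n-1}$
if $n\geq1$ and $\sigma\in\Sigma_{n-1}$,
and the $r_s$ with $s\in\sigma$ if $|\sigma|\geq2$.
\item Outgoing edges $r_s,r_n$ always span a square.
Outgoing edges $r_s,r_{s'}$ span a square
exactly when $\sigma\cup\{s,s'\}\in\Sigma_n$.
\end{itemize}
Give $\Sigma$ its standard cubical subdivision,
whose cubes are the intervals in the poset of non-empty simplices.
The list shows that the component of $c=c(\{s_0\},0)$
is the $2$-skeleton of the telescope $\bigcup_n\Sigma_n\times[n,n+1]$.
The projection of the telescope onto $\Sigma$
is equivariant and is a homotopy equivalence.
By Theorem~\ref{Thm:U}, we can take $\cA=\cU_{A,B}(c)$.
\end{proof}

\section{Relations to known constructions}\label{Sec:Rel}

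\subsection{Separated graph algebras}

A finitely separated graph $(E,C)$ is a directed graph
together with, for each vertex $v$,
a partition $C_v$ of the edges leaving $v$ into finite non-empty sets.
The monoid $M(E,C)$ is generated by the vertices,
subject to $v=\sum_{e\in X}r(e)$ for $X\in C_v$,
where $r(e)$ is the range of $e$.
The algebra $C^*(E,C)$ of \cite{AG2} is universal
for mutually orthogonal projections $v$ and partial isometries $e$ such that
\[
e^*f=\delta_{e,f}\,r(e)\quad(e,f\in X),\qquad \sum_{e\in X}ee^*=v
\]
for all $X\in C_v$.
These relations say that the column $(e^*)_{e\in X}$ is a unitary
from $v$ to $\bigoplus_{e\in X}r(e)$.
Thus $C^*(E,C)$ is $\cU_{A,B}$ for the defining presentation of $M(E,C)$,
and Corollary~\ref{Cor:V} proves the conjecture of Ara and Goodearl.

\begin{corollary}\label{Cor:AG}
For every finitely separated graph $(E,C)$,
the natural map $M(E,C)\to V(C^*(E,C))$ is an isomorphism.
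\end{corollary}

\subsection{Amalgamated free products}

The $K$-groups of the following algebras were studied by Thomsen \cite{T}.
For rings, the result is due to Bergman \cite{Be}.

\begin{corollary}\label{Cor:free}
Let $\cA_1,\cA_2$ be unital $C^*$-algebras
with a common finite dimensional unital $C^*$-subalgebra $\cF$.
For the full amalgamated free product,
the monoid $V(\cA_1*_\cF\cA_2)$ is the push-out of
$V(\cA_1)\leftarrow V(\cF)\to V(\cA_2)$.
\end{corollary}

\begin{proof}
Choose a minimal projection $f_r$ in each simple summand of $\cF$.
Put $\cD=\cA_1\oplus\cA_2$, $a_r=(f_r,0)$ and $b_r=(0,f_r)$.
By means of matrix units, a family $(u_r)$ is the same thing as
a partial isometry from $(1,0)$ to $(0,1)$
which intertwines the two copies of $\cF$.
Hence $\Du\cong M_2(\cA_1*_\cF\cA_2)$.
Since $V(\cF)$ is free on the $[f_r]$, Theorem~\ref{Thm:V} gives the claim.
\end{proof}

\subsection{Katsura's algebras}

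The algebras $\cO_{A,B}$ of \cite{Ka} and the algebras $\cU_{A,B}$
both extend the class of Cuntz--Krieger algebras,
which appear here when $A$ is an identity matrix.
The second matrix is used differently.
In \cite{Ka} it prescribes $K_1$,
while here it allows both sides of a relation to be arbitrary.
In a unital Kirchberg algebra the two non-stable invariants
are determined by the $K$-groups \cite{C},
so our problems required leaving that class.

This has a cost.
The algebras $\cU_{A,B}$ are in general neither simple nor nuclear,
and no classification theorem applies to them.
So Theorem~\ref{Thm:MainV} realizes an action on some algebra
with the given invariant, whereas \cite{Ka} lifts it to a given algebra.
We make no claim on the two problems for nuclear or simple algebras,
or on the realization problem for algebras of real rank zero.

\section{Pencils and Hermitian forms}\label{Sec:pencil}

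In this section and the next, $\cD$, $S_r$ and $T_r$
are as in Theorem~\ref{Thm:V}.

Let $K=(K_r)_{r\in R}$ be a family of finite dimensional Hilbert spaces,
all but finitely many of them zero.
We abbreviate
\[
K\otimes S=\bigoplus_rK_r\otimes S_r,\qquad
K\otimes T=\bigoplus_rK_r\otimes T_r,\qquad
Z=(K\otimes S)\oplus(K\otimes T).
\]
Let $G\subset\wh Z$ be the graph of the unitary $u=\bigoplus_r1\otimes u_r$.
A {\em form} is a family $Q=(Q_r)$ of Hermitian operators on the spaces $K_r$.
The forms make up a finite dimensional real vector space,
in which the invertible ones are dense.
For a form $Q$ we put
\[
q_Q=(Q\otimes1)\oplus(-Q\otimes1)\in\End(Z).
\]
Let $K=K^+_Q\oplus K^0_Q\oplus K^-_Q$ be the decomposition
according to the signs of the eigenvalues.
Then $Z=P_Q\oplus D_Q$, where
\begin{align*}
P_Q&=(K_Q^+\otimes S)\oplus(K_Q^-\otimes T),\\
D_Q&=\big((K_Q^-\oplus K_Q^0)\otimes S\big)\oplus
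\big((K_Q^+\oplus K_Q^0)\otimes T\big).
\end{align*}
We have $q_Q>0$ on $P_Q$ and $q_Q\leq0$ on $D_Q$.

\begin{definition}
A {\em pencil} is a map of $\cD$-modules $L\colon Z\to Y$.
We put
\[
\cQ(L)=\{Q\mid q_Q+tL^*L>0\text{ for some }t>0\}.
\]
For a direct summand $W\subset Y$,
let $L_W\colon Z\to Y/W$ be the induced pencil.
We call $W$ a {\em transversal}
if $L_W\colon G\to\wh{Y/W}$ is invertible.
We call $W$ a {\em frame for} $Q$
if $L_W\colon D_Q\to Y/W$ is invertible and $Q\in\cQ(L_W)$.
\end{definition}

The set $\cQ(L)$ is convex,
and the condition $Q\in\cQ(L)$ is open in the pair $(Q,L)$.
We have $\cQ(L_W)\subset\cQ(L)$.
By Lemma~\ref{Lem:Finsler}, the last condition on a frame
can be replaced by the condition that $q_Q>0$ on $\ker L_W$.
If $W$ is a transversal, then $\wh Y=L(G)\oplus\wh W$.

The next lemma is where the universal property of $\Du$ matters.

\begin{lemma}\label{Lem:sep}
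If $L\colon G\to\wh Y$ is left invertible, then $\cQ(L)\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of states of $\End(Z)$ which vanish on $L^*L$.
The functionals $Q\mapsto\omega(q_Q)$, for $\omega\in\Omega$,
make up a compact convex subset of the dual of the space of forms.
Suppose that this subset does not contain $0$.
Then there is a form $Q$ with $\omega(q_Q)>0$ for all $\omega\in\Omega$,
and $Q\in\cQ(L)$ by Lemma~\ref{Lem:Finsler}.

It remains to exclude a state $\omega\in\Omega$
with $\omega(q_Q)=0$ for all $Q$.
The algebra $\End(Z)$ is a corner of a matrix algebra over $\cD$.
So the GNS construction gives a representation $H_0$ of $\cD$
and a unit vector $(\xi,\eta)\in Z(H_0)$ which represents $\omega$.
We have $L(\xi,\eta)=0$.
Using an orthonormal basis of $K_r$, write the $r$-th components
of $\xi$ and $\eta$ as tuples
$(\xi_{r,k})_k$ in $S_r(H_0)$ and $(\eta_{r,k})_k$ in $T_r(H_0)$.
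The vanishing of all $\omega(q_Q)$ means that
\[
\ip{\xi_{r,k}}{\xi_{r,l}}=\ip{\eta_{r,k}}{\eta_{r,l}}
\qquad\text{for all $r,k,l$.}
\]
Hence $\xi_{r,k}\mapsto\eta_{r,k}$ defines an isometry for each $r$.
By Lemma~\ref{Lem:rep}, there is a representation of $\Du$
in which $\eta=u\xi$.
In it we have $L(\xi,u\xi)=0$ with $\xi\neq0$.
This contradicts left invertibility.
\end{proof}

\begin{lemma}\label{Lem:frame}
Let $Q\in\cQ(L)$.
\begin{enumerate}
\item The frames for $Q$ are the kernels of the members
of a non-empty convex set of maps $\pi\colon Y\to D_Q$
with $\pi L|_{D_Q}=1$.
In particular, they are all isomorphic to $Y/L(D_Q)$.
\item Suppose that $Q$ is invertible and that $W$ is a frame for $Q$.
Let $\kappa_Q$ be the orthogonal projection of $Z$ onto $D_Q$.
Then
\[
L_W\circ\big(\kappa_Q+s(1-\kappa_Q)\big)\colon G\to\wh{Y/W}
\]
is invertible for all $s\in[0,1]$.
In particular, $W$ is a transversal.
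\end{enumerate}
\end{lemma}

\begin{proof}
We drop the subscript $Q$, and write $L_P,L_D$ for the restrictions of $L$.

(1) The summands $W$ for which $L_W$ is invertible on $D$
are the kernels of the maps $\pi\colon Y\to D$ with $\pi L_D=1$.
For such a map put $C=\pi L_P$.
Then $\ker L_W=\{x-Cx\mid x\in P\}$, and
\[
\ip{x-Cx}{q(x-Cx)}=\ip{x}{|q|x}-\ip{Cx}{|q|Cx}.
\]
Since $|q|>0$ on $P$, it follows that $W$ is a frame exactly when
\begin{equation}\label{Eq:contr}
\big\|\,|q|^{1/2}\,C\,(|q|\big|_P)^{-1/2}\big\|<1 .
\end{equation}
This is a convex condition on $\pi$.

To find a solution, choose $t,\e>0$ with $q+tL^*L\geq\e$.
Give $P$ the inner product defined by $|q|$,
and $D$ the one defined by $|q|+\e$.
For the rest of this paragraph,
norms and adjoints refer to these inner products.
We have
\[
\ip{y}{y}\leq\ip{x}{x}+t\ip{L(x+y)}{L(x+y)}\qquad(x\in P,\ y\in D).
\]
Put $H=(t^{-1}+L_PL_P^*)^{-1}$ and substitute $x=-L_P^*HL_Dy$.
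Then $L(x+y)=t^{-1}HL_Dy$,
and the right-hand side equals $\ip{L_Dy}{HL_Dy}$.
Thus $N=L_D^*HL_D\geq1$.
The map $\pi=N^{-1}L_D^*H$ satisfies $\pi L_D=1$ and
\[
\|\pi L_P\|\leq\|N^{-1}L_D^*H^{1/2}\|\,\|H^{1/2}L_P\|
=\|N^{-1}\|^{1/2}\,\|H^{1/2}L_P\|<1 .
\]
This implies \eqref{Eq:contr}.

(2) Define $v\colon\wh P\to\wh D$ to be $u$ on the part $K^+\otimes S$
and $u^*$ on the part $K^-\otimes T$.
Then $G=\{x+vx\mid x\in\wh P\}$.
Since $Q$ acts on the factors $K_r$, the unitary $v$ intertwines $|q|$.
So it is also unitary for the inner products defined by $|q|$,
for which $C$ is a strict contraction by \eqref{Eq:contr}.
Therefore $x\mapsto\pi L(sx+vx)=(sC+v)x$ is invertible.
\end{proof}

Next we see how frames change near a possibly singular form $Q$.
For $Q'$ close to $Q$, let $K'$ be the spectral subspace of $Q'$
which belongs to the eigenvalues near $0$.
It converges to $K_Q^0$ as $Q'\to Q$.
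If $Q'$ is invertible, write $K'=K'_+\oplus K'_-$
according to the signs of these eigenvalues.

\begin{lemma}\label{Lem:local}
Let $W$ be a frame for $Q$.
For all invertible $Q'$ close enough to $Q$, the map
\[
W\oplus(K'\otimes S)\oplus(K'\otimes T)\to Y
\]
given by the inclusion and by $L$ is left invertible, and
\[
W'=W\oplus L(K'_+\otimes S)\oplus L(K'_-\otimes T)
\]
is a frame for $Q'$.
\end{lemma}

\begin{proof}
Put $J=(K'_+\otimes S)\oplus(K'_-\otimes T)$.
Let $Q''$ be obtained from $Q'$ by replacing the eigenvalues near $0$ by $0$.
As $Q'\to Q$, we have $Q''\to Q$,
and the projection onto $D_{Q''}$ converges to the one onto $D_Q$.
So for $Q'$ close to $Q$, the map $L_W$ is invertible on $D_{Q''}$.
This gives the first assertion.
Since $D_{Q''}=J\oplus D_{Q'}$, it also shows that
$L_{W'}$ is invertible on $D_{Q'}$,
and that $\ker L_{W'}=\ker L_W\oplus J$.

Write $q_{Q'}=q_{Q''}+k_+-k_-$,
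where $k_\pm$ are the positive and negative parts of $q_{Q'-Q''}$.
The operators $q_{Q''}$ and $k_-$ vanish on $J$.
The operator $k_+$ vanishes on $J^\perp$, and $k_+>0$ on $J$.
Since $q_{Q''}-k_-\to q_Q$, we have $q_{Q''}-k_->0$ on $\ker L_W$
for $Q'$ close to $Q$.
For $x\in\ker L_W$ and $y\in J$, we have
\[
\ip{x+y}{q_{Q'}(x+y)}=\ip{x}{(q_{Q''}-k_-)x}+\ip{x_J+y}{k_+(x_J+y)},
\]
where $x_J$ is the orthogonal projection of $x$ to $J$.
The substitution $(x,y)\mapsto(x,x_J+y)$ is invertible.
Hence $q_{Q'}>0$ on $\ker L_{W'}$.
\end{proof}

\begin{lemma}\label{Lem:trans}
Let $W$ be a transversal.
Then $\cQ(L_W)$ is a non-empty convex subset of $\cQ(L)$.
Every $Q\in\cQ(L_W)$ is invertible and has $W$ as a frame.
\end{lemma}

\begin{proof}
The set is non-empty by Lemma~\ref{Lem:sep}.
Take $Q$ in it, and let $W_0\subset Y/W$ be a frame for $Q$
with respect to the pencil $L_W$.
By Lemma~\ref{Lem:local}, the form $Q+\e$ has, for small $\e>0$,
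a frame isomorphic to $W_0\oplus(K_Q^0\otimes S)$.
By Lemma~\ref{Lem:frame}, this frame is a transversal for $L_W$.
But $L_W(G)$ is all of $\wh{Y/W}$, so this transversal is zero.
Hence $W_0=0$, which means that $W$ is a frame for $Q$.
Since every $S_r$ is non-zero, we also get $K_Q^0=0$.
\end{proof}

\begin{proposition}\label{Prop:class}
Any two transversals of a pencil have the same class
in the quotient of $V(\cD)$ by the relations $[S_r]=[T_r]$.
\end{proposition}

\begin{proof}
For an invertible $Q'\in\cQ(L)$, let $\mu(Q')$ be the class of its frames
in the quotient monoid.
Let $Q\in\cQ(L)$ be arbitrary, with a frame $W$.
By Lemma~\ref{Lem:local}, for all invertible $Q'$ near $Q$,
the element $\mu(Q')$ is the class of $W\oplus(K_Q^0\otimes S)$.
The invertible forms are dense,
so $\mu$ extends to a locally constant function on $\cQ(L)$.
As $\cQ(L)$ is convex, $\mu$ is constant.
By Lemma~\ref{Lem:trans},
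every transversal is a frame for some invertible form.
\end{proof}

\section{Projections over $\Du$}\label{Sec:V}

We first attach a pencil to each map in a dense set.

\begin{definition}
Let $E,E'$ be $\cD$-modules.
A {\em circuit} from $E$ to $E'$ consists of the following data.
\begin{itemize}
\item {\em Gates} $l=1,\ldots,m$, each with a label $r_l\in R$
and a sign $\e_l=\pm1$.
We put $(I_l,O_l)=(S_{r_l},T_{r_l})$ if $\e_l=1$,
and $(I_l,O_l)=(T_{r_l},S_{r_l})$ if $\e_l=-1$.
We write $I=\bigoplus I_l$, $O=\bigoplus O_l$ and
$v=\bigoplus u_{r_l}^{\e_l}\colon\wh I\to\wh O$.
\item Maps of $\cD$-modules $f\colon E\oplus O\to I$
and $g\colon E\oplus O\to E'$,
such that the component of $f$ in $I_l$ vanishes on $O_k$ for $k\geq l$.
\end{itemize}
For $x\in\wh E$, the equation $\xi=f(x,v\xi)$ can be solved recursively
and has a unique solution $\xi(x)\in\wh I$.
The {\em value} of the circuit is the map
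$\varphi\colon\wh E\to\wh E'$ given by $\varphi(x)=g(x,v\xi(x))$.
\end{definition}

The maps defined over $\cD$ and the maps $u_r^{\pm1}$ are values of circuits.
Sums and composites of values are values,
as one sees by placing circuits side by side or one after the other.
The $*$-algebra generated by $\cD$ and the entries of the $u_r$
is dense in $\Du$.
Hence the values of circuits are dense among all maps $\wh E\to\wh E'$.

Given a circuit, let $K_r$ be the Hilbert space
with the gates of label $r$ as an orthonormal basis.
Reordering the summands identifies $Z$ with $I\oplus O$,
and $G$ with the graph of $v$.
Put $Y=E'\oplus I$, and define $L\colon Z\to Y$ and $j\colon E\to Y$ by
\[
L(\xi,\eta)=\big(-g(0,\eta),\ \xi-f(0,\eta)\big),\qquad
j(x)=\big(g(x,0),\ f(x,0)\big).
\]
With $\zeta(x)=(\xi(x),v\xi(x))\in G$, we have
\begin{equation}\label{Eq:j}
j(x)=L\zeta(x)+(\varphi(x),0)\qquad(x\in\wh E).
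\end{equation}

\begin{lemma}\label{Lem:circuit}
The summand $E'\subset Y$ is a transversal.
If $\varphi$ is left invertible, then $j$ is left invertible over $\cD$,
and $L_{jE}\colon G\to\wh{Y/jE}$ is left invertible
with cokernel isomorphic to $\coker\varphi$.
If $\varphi$ is invertible, then $jE$ is a transversal.
\end{lemma}

\begin{proof}
The map $\xi\mapsto L_{E'}(\xi,v\xi)=\xi-f(0,v\xi)$ is unipotent,
so $E'$ is a transversal.
By \eqref{Eq:j}, the map
\[
\Phi\colon G\oplus\wh E\to\wh Y=L(G)\oplus\wh E',\qquad
\Phi(\zeta,x)=L\zeta+jx,
\]
is triangular, and its diagonal entries are an isomorphism and $\varphi$.
Suppose that $\varphi$ is left invertible.
Then so is $\Phi$, and $\coker\Phi\cong\coker\varphi$.
In particular $j^*j$ is invertible over $\Du$,
and hence over the subalgebra $\cD$.
The remaining assertions follow on dividing the source of $\Phi$ by $\wh E$
and its target by $j\wh E$.
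\end{proof}

For separated graphs, the next lemma follows from the computation
of $K$-groups in \cite{AG2}.
The forms give a short proof in general.

\begin{lemma}\label{Lem:K0}
The map $K_0(\cD)\to K_0(\Du)$ is surjective.
\end{lemma}

\begin{proof}
It suffices to show that $[p]$ is in the image
for every projection $p\in\End(\wh E)$.
Choose a circuit $(f,g)$ whose value $p'$ satisfies $\|p-p'\|<1/2$.
For $\lambda\in\T$, replace $g$ by
$g_\lambda(x,\eta)=x+(\lambda-1)g(x,\eta)$.
The new circuit has the invertible value $\varphi_\lambda=1+(\lambda-1)p'$,
and $\beta(\varphi)=[p]$ in the notation of Subsection~\ref{ssec:Bott}.
Let $L_\lambda,j_\lambda,\Phi_\lambda$ be the associated maps.
The map $x\mapsto\zeta(x)$ does not depend on $\lambda$, and
\[
\Phi_\lambda(\zeta-\zeta(x),x)=L_\lambda\zeta+(\varphi_\lambda(x),0).
\]
With respect to $\wh Y=\wh E'\oplus\wh I$, the right-hand side is triangular.
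Its diagonal entries are $\varphi_\lambda$
and an isomorphism $G\to\wh I$ which does not depend on $\lambda$.
Hence $\beta(\Phi)=[p]$.

The sets $\cQ((L_\lambda)_{j_\lambda E})$ are non-empty and convex,
and membership in them is an open condition in $\lambda$.
So a partition of unity gives a continuous choice of forms $Q(\lambda)$ in them.
By Lemma~\ref{Lem:trans},
each $Q(\lambda)$ is invertible and has $j_\lambda E$ as a frame.
By Lemma~\ref{Lem:frame}~(2), the loop $\Phi$ is homotopic,
through loops of isomorphisms, to
\[
\Psi_\lambda(\zeta,x)=L_\lambda\kappa_{Q(\lambda)}\zeta+j_\lambda x .
\]
Complex vector bundles over $\T$ are trivial.
So there is a loop $h_\lambda$ in $\prod_rU(K_r)$
which carries $K^\pm_{Q(1)}$ onto $K^\pm_{Q(\lambda)}$.
It acts on $Z$, preserves $G$, and satisfies
$\kappa_{Q(\lambda)}=h_\lambda\kappa_{Q(1)}h_\lambda^{-1}$.
Thus $\Psi_\lambda$ is the composite of the three isomorphisms
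\[
G\oplus\wh E\xrightarrow{h_\lambda^{-1}\oplus1}G\oplus\wh E
\xrightarrow{\kappa_{Q(1)}\oplus1}\wh D_{Q(1)}\oplus\wh E
\xrightarrow{(L_\lambda h_\lambda,\ j_\lambda)}\wh Y .
\]
The second is constant.
The third is defined over $\cD$,
and so is the first when $G$ is identified with $\wh{K\otimes S}$.
Hence $[p]=\beta(\Psi)$ comes from $K_0(\cD)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:V}]
Since $\wh S_r\cong\wh T_r$, the map factors through the quotient monoid.

Suppose that $\wh E\cong\wh E'$.
By density, some circuit from $E$ to $E'$ has an invertible value.
By Lemma~\ref{Lem:circuit}, both $jE\cong E$ and $E'$
are transversals of its pencil.
By Proposition~\ref{Prop:class},
they have the same class in the quotient monoid.
This proves injectivity.

Let $\cE$ be a $\Du$-module.
By Lemma~\ref{Lem:K0},
and because every $\Du$-module is a summand of one coming from $\cD$,
there are $\cD$-modules $E,E'$ with $\cE\oplus\wh E\cong\wh E'$.
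Thus $\cE\cong\coker\varphi_0$
for a map $\varphi_0\colon\wh E\to\wh E'$ with a left inverse $\psi$.
Choose a circuit whose value $\varphi$
satisfies $\|(\varphi-\varphi_0)\psi\|<1$.
Then $\varphi=(1+(\varphi-\varphi_0)\psi)\varphi_0$
is left invertible with cokernel isomorphic to $\cE$.
By Lemmas~\ref{Lem:circuit} and \ref{Lem:sep},
the open set $\cQ(L_{jE})$ is non-empty,
so it contains an invertible form.
By Lemma~\ref{Lem:frame}, the pencil $L_{jE}$ has a transversal $W$.
Therefore $\cE\cong\wh{Y/jE}\big/L_{jE}(G)\cong\wh W$.
This proves surjectivity.
\end{proof}

\section{Unitaries over $\cU_{A,B}$}\label{Sec:U}

Now let $\cD=c_0(\Lambda)$ and $\Du=\cU_{A,B}$.
Proposition~\ref{Prop:class} used only that $\cQ(L)$ is connected.
We use its simple connectedness to construct an inverse of $\Theta$.

Fix a pencil $L\colon Z\to Y$, and put $k_r=\dim K_r$.
Only the finitely many $r$ with $k_r\neq0$ play a role.
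For $Q\in\cQ(L)$, let $\nu_r(Q)$ and $n_r(Q)$ be the numbers
of negative and of zero eigenvalues of $Q_r$, and put
\[
\square(Q)=\prod_r\,[\nu_r(Q),\ \nu_r(Q)+n_r(Q)]\subset\R^{(R)} .
\]
We divide this box into unit cubes.
For a lattice point $\nu$, put
\[
w(\nu)=[Y]-\sum_r\big(\nu_rA_r+(k_r-\nu_r)B_r\big)\in\Z^{(\Lambda)} .
\]
If $W$ is a frame for $Q$, then $[Y]=[W]+[D_Q]$.
So for $0\leq i_r\leq n_r(Q)$ we have
\begin{equation}\label{Eq:w}
w(\nu(Q)+i)=[W]+\sum_r\big((n_r(Q)-i_r)A_r+i_rB_r\big).
\end{equation}
This shows that $w(\nu)\in F$ for the lattice points of $\square(Q)$.
It also shows that $w(\nu)\geq A_r$
if an edge of the box starts at $\nu$ in the direction $r$,
and that $w(\nu)\geq A_r+A_s$
if a square starts there in the directions $r,s$.
Hence $w$ extends to a cellular map from the $2$-skeleton of $\square(Q)$
to $X_{A,B}$, which sends edges in the direction $r$ to edges with label $r$.

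The sets $\mathcal N(Q)=\{Q'\in\cQ(L)\mid\square(Q')\subset\square(Q)\}$
form an open cover of $\cQ(L)$, by continuity of eigenvalues.
For $Q',Q''\in\mathcal N(Q)$,
join $\nu(Q')$ to $\nu(Q'')$ by an edge path in $\square(Q)$,
and apply $w$.
The $2$-skeleton of a box is simply connected,
so the resulting element of $\Pi_{A,B}$ does not depend on the path.
It does not depend on $Q$ either,
since the path can be taken in the smallest box containing the two points.
These elements compose correctly for three forms in one set $\mathcal N(Q)$.
Subdividing paths and homotopies so that each piece lies in a member of the cover,
we obtain a functor from the fundamental groupoid of $\cQ(L)$ to $\Pi_{A,B}$.
Since $\cQ(L)$ is convex, any two forms $Q,Q'\in\cQ(L)$ thus determine a morphism
\[
\rho(Q,Q')\colon w(\nu(Q))\to w(\nu(Q')),
\]
and $\rho(Q',Q'')\circ\rho(Q,Q')=\rho(Q,Q'')$.
We can compute $\rho(Q,Q')$ from the boxes of the forms
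on the segment from $Q$ to $Q'$.
So it depends on the pencil only through $[Y]$.

For transversals $W$ and $W'$,
let $\tau(W,W')\colon\wh W\to\wh W'$ be the isomorphism
given by projection along $L(G)$.

\begin{proposition}\label{Prop:tau}
Let $Q,Q'\in\cQ(L)$ be invertible forms with frames $W,W'$.
Then $[\tau(W,W')]=\Theta(\rho(Q,Q'))$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:frame}, two frames for the same invertible form
are joined by a continuous path of frames, all of which are transversals.
So the left-hand side does not depend on the choice of the frames.
Both sides are compatible with composition,
$\cQ(L)$ is connected, and the invertible forms are dense.
Hence it suffices to prove the formula
for the invertible forms in a small ball around an arbitrary $Q_0\in\cQ(L)$.

Let $W_0$ be a frame for $Q_0$.
By Lemma~\ref{Lem:local}, the form $Q=Q_0+\e$, for small $\e>0$, has the frame
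$W=W_0\oplus L(K^0_{Q_0}\otimes S)$.
It is enough to treat this $Q$ and an arbitrary invertible $Q'$ near $Q_0$.
In the notation of Lemma~\ref{Lem:local}, put
\[
W'=W_0\oplus L(K'_+\otimes S)\oplus L(K'_-\otimes T),\qquad
W''=W_0\oplus L(K'\otimes S).
\]
Then $W'$ is a frame for $Q'$.
We have $L(\xi,0)\equiv-L(0,u\xi)$ modulo $L(G)$.
It follows that $W''$ is also a transversal,
and that $\tau(W'',W')$ is $-u$ on the part $K'_-\otimes S$
and the identity on the other parts.
Its class is the image under $\Theta\circ w$ of a monotone edge path
in $\square(Q_0)$ from $\nu(Q_0)=\nu(Q)$ to $\nu(Q')$.
This is $\Theta(\rho(Q,Q'))$.

Finally, $K'\to K^0_{Q_0}$ as $Q'\to Q_0$.
So there are isomorphisms $h\colon W\to W''$ over $\cD$
which converge to the inclusion $W\subset Y$.
Then $\tau(W'',W)h$ converges to the identity of $\wh W$.
Hence $[\tau(W,W'')]$ is an identity for $Q'$ near $Q_0$,
and the formula follows.
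\end{proof}

Let $\mathfrak c$ be a circuit from $E$ to $E'$ with invertible value $\varphi$.
By Lemma~\ref{Lem:circuit}, both $jE$ and $E'$ are transversals.
Choose $Q\in\cQ(L_{jE})$ and $Q'\in\cQ(L_{E'})$, and put
\[
\ind(\mathfrak c)=\rho(Q,Q')\colon[E]\to[E'] .
\]
By Lemma~\ref{Lem:trans}, the two sets of choices
are convex and consist of invertible forms.
So $\nu$ is constant on each of them,
and $\ind(\mathfrak c)$ does not depend on the choices.
By \eqref{Eq:j} we have $\varphi=\tau(jE,E')\circ j$.
Proposition~\ref{Prop:tau} therefore gives
\begin{equation}\label{Eq:full}
\Theta(\ind(\mathfrak c))=[\varphi].
\end{equation}

\begin{lemma}\label{Lem:homotopy}
The morphism $\ind(\mathfrak c)$ depends only on the path component
of $\varphi$ in the space of isomorphisms $\wh E\to\wh E'$.
\end{lemma}

\begin{proof}
First keep the gates fixed, and vary $(f,g)$ continuously
so that the value stays invertible.
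The pencils $L_{jE}$ and $L_{E'}$ vary continuously,
so the same $Q$ and $Q'$ can be used for all nearby circuits.
Thus $\ind$ does not change under such a deformation.

Next, call the gate $l$ {\em idle} if $f$ and $g$ vanish on $O_l$.
We claim that removing an idle gate does not change $\ind$.
The component of $f$ in $I_l$ can be deformed to $0$
without changing the value.
After that, $L$ is the direct sum of the pencil of the smaller circuit
and the projection $I_l\oplus O_l\to I_l$,
and $jE,E'$ are those of the smaller circuit.
If $Q,Q'$ are chosen for the smaller circuit,
then $Q\oplus(-\e_l)$ and $Q'\oplus(-\e_l)$ serve for the larger one.
Along the segment between them, the boxes are those of the smaller circuit
up to a fixed translation.
The values of $w$ are the same,
because $[Y]$ and the sum subtracted from it both grow by $[I_l]$.
This proves the claim.

Now let $\mathfrak c_0,\mathfrak c_1$ have values $\varphi_0,\varphi_1$
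such that $(1-s)\varphi_0+s\varphi_1$ is invertible for all $s\in[0,1]$.
Place the two circuits side by side, with the output map $(1-s)g_0+sg_1$.
By the first paragraph, $\ind$ of this circuit does not depend on $s$.
For $s=0$ the gates of $\mathfrak c_1$ can be removed as idle gates,
starting from the last one.
For $s=1$ the same holds for the gates of $\mathfrak c_0$.
Hence $\ind(\mathfrak c_0)=\ind(\mathfrak c_1)$.

The isomorphisms form an open set in which the values of circuits are dense.
So any two values in one path component are joined by a polygonal path
of isomorphisms whose corners are values of circuits.
The lemma follows.
\end{proof}

\begin{lemma}\label{Lem:path}
For every edge path $\pi$ in $X_{A,B}$ from $c$ to $d$,
there is a circuit $\mathfrak c$ from $E_c$ to $E_d$
whose value represents $\Theta([\pi])$ and which satisfies
$\ind(\mathfrak c)=[\pi]$.
\end{lemma}

\begin{proof}
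Let the edges of $\pi$ have labels $r_1,\ldots,r_m$
and orientations $\e_1,\ldots,\e_m$, and take these as the gates.
We connect the standard basis vectors of $E_c\oplus O$
to those of $Y=E_d\oplus I$ by {\em wires}, respecting the grading.
At time $0$, a wire starts at each basis vector of $E_c$.
At time $l=1,\ldots,m$, we let some of the open wires end
at the basis vectors of $I_l$,
and start new wires at the basis vectors of $O_l$.
This is possible because the degrees of the open wires
always add up to the current vertex of $\pi$.
At time $m+1$, the remaining wires end at the basis vectors of $E_d$.
The wires define an isomorphism $(g,f)\colon E_c\oplus O\to E_d\oplus I$,
and hence a circuit $\mathfrak c$.
Its value is the composite of the maps $1\oplus u_{r_l}^{\e_l}$
and permutations, so it represents $\Theta([\pi])$.

For $(\xi,\eta)\in I\oplus O$ and a wire $\omega$,
let $\eta_\omega$ and $\xi_\omega$ be the coordinates
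at its start and at its end.
We put $\eta_\omega=0$ if it starts at time $0$,
and $\xi_\omega=0$ if it ends at time $m+1$.
The wires index a basis of $Y$,
and the coordinates of $L(\xi,\eta)$ are $\xi_\omega-\eta_\omega$.

For real $\theta$, let $Q(\theta)$ be the diagonal form
whose entry at the gate $l$ is $\e_l(l-\theta)$.
The quadratic form of $q_{Q(\theta)}$ is a sum over the wires,
and a wire $\omega$ from time $l$ to time $l'>l$ contributes
\[
(\theta-l)|\eta_\omega|^2+(l'-\theta)|\xi_\omega|^2 .
\]
This is positive definite if $l<\theta<l'$.
If $\xi_\omega=\eta_\omega$, it equals $(l'-l)|\xi_\omega|^2$.
Let $W_\theta\subset Y$ be spanned by the wires with $l<\theta<l'$.
We have shown that $q_{Q(\theta)}>0$ on $\ker L_{W_\theta}$.
So $Q(\theta)\in\cQ(L_{W_\theta})$ by Lemma~\ref{Lem:Finsler}.

Since $W_{1/2}=jE_c$ and $W_{m+1/2}=E_d$,
we can compute $\ind(\mathfrak c)$ along the segment
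$Q(\theta)$, $1/2\leq\theta\leq m+1/2$.
The form is singular only at $\theta=1,\ldots,m$.
At $\theta=l$ its box is a single edge in the direction $r_l$,
and $\nu_{r_l}$ changes by $\e_l$ as $\theta$ passes $l$.
Thus $\ind(\mathfrak c)$ is the class of the edge path from $c$
with labels $r_l$ and orientations $\e_l$.
This path is $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:U}]
Every morphism of $\cG_{A,B}$ is represented by the value of a circuit.
By Lemma~\ref{Lem:homotopy},
$\ind$ induces a map $\cG_{A,B}\to\Pi_{A,B}$.
It is a right inverse of $\Theta$ by \eqref{Eq:full},
and a left inverse by Lemma~\ref{Lem:path}.
\end{proof}

\begin{thebibliography}{HMP}

\bibitem[AG1]{AG1} P.~Ara and K.~R.~Goodearl,
{\em Leavitt path algebras of separated graphs},
J. Reine Angew. Math. {\bf 669} (2012), 165--224.

\bibitem[AG2]{AG2} P.~Ara and K.~R.~Goodearl,
{\em $C^*$-algebras of separated graphs},
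J. Funct. Anal. {\bf 261} (2011), 2540--2568.

\bibitem[AMP]{AMP} P.~Ara, M.~A.~Moreno and E.~Pardo,
{\em Nonstable $K$-theory for graph algebras},
Algebr. Represent. Theory {\bf 10} (2007), 157--178.

\bibitem[AJT]{AJT} S.~Araki, I.~M.~James and E.~Thomas,
{\em Homotopy-abelian Lie groups},
Bull. Amer. Math. Soc. {\bf 66} (1960), 324--326.

\bibitem[AB]{AB} M.~Atiyah and R.~Bott,
{\em On the periodicity theorem for complex vector bundles},
Acta Math. {\bf 112} (1964), 229--247.

\bibitem[Be]{Be} G.~M.~Bergman,
{\em Modules over coproducts of rings}, and
{\em Coproducts and some universal ring constructions},
Trans. Amer. Math. Soc. {\bf 200} (1974), 1--32 and 33--88.

\bibitem[BD]{BD} G.~M.~Bergman and W.~Dicks,
{\em Universal derivations and universal ring constructions},
Pacific J. Math. {\bf 79} (1978), 293--337.

\bibitem[Bl]{Bl} B.~Blackadar,
{\em $K$-theory for operator algebras}, second edition,
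Cambridge University Press, 1998.

\bibitem[BRR]{BRR} E.~Blanchard, R.~Rohde and M.~R\o rdam,
{\em Properly infinite $C(X)$-algebras and $K_1$-injectivity},
J. Noncommut. Geom. {\bf 2} (2008), 263--282.

\bibitem[C]{C} J.~Cuntz,
{\em $K$-theory for certain $C^*$-algebras},
Ann. of Math. {\bf 113} (1981), 181--197.

\bibitem[GS]{GS} V.~Guba and M.~Sapir,
{\em Diagram groups},
Mem. Amer. Math. Soc. {\bf 130} (1997), no.~620.

\bibitem[HMP]{HMP} J.~W.~Helton, S.~McCullough and M.~Putinar,
{\em A non-commutative Positivstellensatz on isometries},
J. Reine Angew. Math. {\bf 568} (2004), 71--80.

\bibitem[J]{J} X.~Jiang,
{\em Nonstable $K$-theory for $\mathcal Z$-stable $C^*$-algebras},
preprint, 1997.

\bibitem[Ka]{Ka} T.~Katsura,
{\em A construction of actions on Kirchberg algebras
which induce given actions on their $K$-groups},
J. Reine Angew. Math. {\bf 617} (2008), 27--65; arXiv:math/0608093.

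\bibitem[MT]{MT} A.~Megretski and S.~Treil,
{\em Power distribution inequalities in optimization
and robustness of uncertain systems},
J. Math. Systems Estim. Control {\bf 3} (1993), 301--319.

\bibitem[P]{P} F.~Paganini,
{\em Sets and constraints in the analysis of uncertain systems},
Ph.D. thesis, California Institute of Technology, 1996.

\bibitem[R]{R} M.~R\o rdam,
{\em A simple $C^*$-algebra with a finite and an infinite projection},
Acta Math. {\bf 191} (2003), 109--142.

\bibitem[STW]{STW} C.~Schafhauser, A.~Tikuisis and S.~White,
{\em Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[T]{T} K.~Thomsen,
{\em On the $KK$-theory and $E$-theory of amalgamated free products
of $C^*$-algebras},
J. Funct. Anal. {\bf 201} (2003), 30--56.

\bibitem[V]{V} J.~Villadsen,
{\em Simple $C^*$-algebras with perforation},
J. Funct. Anal. {\bf 154} (1998), 110--116.

\bibitem[Z]{Z} K.~Ziemia\'nski,
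{\em On execution spaces of PV-programs},
Theoret. Comput. Sci. {\bf 619} (2016), 87--98.

\end{thebibliography}

\end{document}
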